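\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\om}{\omega}
\newcommand{\hom}{\widehat{\omega}}
\renewcommand{\hom}{\widehat{\omega}}
\newcommand{\bom}{\overline{\omega}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

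\begin{document}

\title[Vortex liquids in the full dilute regime]{Ginzburg-Landau vortex liquids in bounded domains: the full dilute regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We derive the hydrodynamic limit of the time-dependent Ginzburg-Landau equation with Dirichlet boundary conditions for any number $n$ of vortices with $1\ll n\ll|\log\e|$. The only assumption on the initial data is that their normalized energy densities converge to a probability measure. The limit holds for all time and up to the boundary, where vortices may accumulate. Every solution of the limit problem has finite energy at positive times and satisfies the energy identity. Solutions with bounded, compactly supported initial density are unique until they reach the boundary. The range of $n$ is optimal for this limit, and for vortex sheets the passage to a subsequence cannot be avoided.
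\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be smooth, bounded and simply connected, put $L=|\log\e|$, and let $u=u_\e:[0,\infty)\times\Omega\to\C$ solve
\begin{align}
\frac nL\,\p_tu&=\Delta u+\frac1{\e^2}u(1-|u|^2)\quad\text{in }\Omega,\label{gl}\\
u&=g_\e\quad\text{on }\p\Omega.\label{bc}
\end{align}
The datum $g_\e\in C^2(\p\Omega;S^1)$ has degree $n=n_\e\ge1$, and we assume throughout that
\begin{equation}\label{sigma}
\sigma_\e:=\frac1{2\pi n}(ig_\e,\p_\tau g_\e)\to\sigma\quad\text{in }C^1(\p\Omega)\text{ as }\e\to0.
\end{equation}
Here $(a,b)=\operatorname{Re}(\bar ab)$, $\nu$ is the outer normal, $\tau=\nu^\perp$, and $(x_1,x_2)^\perp=(-x_2,x_1)$. The main example is $g_\e=e^{in\theta+i\varphi_\star}$, with $0\in\Omega$, $\theta$ the polar angle, $\varphi_\star\in C^2$ and $n\to\infty$. We do not require $\sigma$ to have a sign. The factor $n/L$ selects the time scale on which a cloud of $n$ vortices moves a distance of order one.

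The quantities that describe the vortices are
\begin{align*}
\text{energy density}\quad&e_\e(u)=\tfrac12|\nabla u|^2+\tfrac1{4\e^2}(1-|u|^2)^2,\\
\text{supercurrent}\quad&j(u)=(iu,\nabla u),\\
\text{Jacobian}\quad&J(u)=\det\nabla u=\tfrac12\curl j(u).
\end{align*}
The energy $E_\e(u)=\int_\Omega e_\e(u)$ decreases along the flow. A vortex of degree one carries energy close to $\pi L$, so we measure the density of vortices by
\[
\om_\e=\frac{e_\e(u_\e)}{\pi nL}.
\]

\subsection{Vortex dynamics and vortex liquids}

For bounded $n$, the vortices follow the gradient flow of the renormalized energy of Bethuel-Brezis-H\'elein \cite{BBH}. This was proved by Lin \cite{Lin} and Jerrard-Soner \cite{JS98}, and extended to rough data and past collisions in \cite{BOS,Ser07}. For large $n$, E \cite{E} and Chapman-Rubinstein-Schatzman \cite{CRS} proposed a mean field equation, which in the present setting reads
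\begin{equation}\label{mfe}
\p_t\om+\dive(\om V)=0,\qquad V=2\nabla h,\qquad \Delta h=2\pi\om,\qquad \p_\nu h=2\pi\sigma\ \text{ on }\p\Omega.
\end{equation}
Lin-Zhang \cite{LZ} obtained its version on $\R^2$ from the point vortex system. See \cite{AS,SV} for the analysis of equations of this type.

Kurzke-Spirn \cite{KS} gave the first derivation of \eqref{mfe} from \eqref{gl}--\eqref{bc}. They allow vortex sheets as initial data, and they obtain a weak solution in the interior of $\Omega$ along a subsequence. Their proof follows each vortex. It requires
\[
n\le(\log\log L)^{1/4},
\]
a lower bound on the initial distances between vortices, and an initial energy within $O(L^{-2/5})$ of the minimum for the given vortex positions. They leave open the boundary condition and the uniqueness of the limit.

Serfaty \cite{Ser17} reached $1\ll n\ll L$ by a modulated energy method. Her theorem is set in the whole plane, and it assumes a limiting supercurrent of class $C^{1,\gamma}$ and an initial modulated energy at most $\pi nL+o(n^2)$. She also showed that a different, compressible equation arises when $n$ is comparable to $L$. Duerinckx-Serfaty \cite{DS} added pinning and forcing and treated $L\ll n\ll L\log L$, under assumptions of the same kind. Both papers name the boundary as an unresolved difficulty. To our knowledge, the range of \cite{KS} has remained the best one in a bounded domain, and also the best one for irregular densities.

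\subsection{Results}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\Omega$ and $\sigma$, and we always take $\e$ small. The probability measures on $\Ob$ are denoted by $\cP(\Ob)$. Weak convergence of measures is tested against $C(\Ob)$.

Let $N(x,y)=N(y,x)$ be the Neumann function,
\[
\Delta N(\cdot,y)=2\pi\delta_y\ \text{ in }\Omega,\qquad \p_\nu N(\cdot,y)=2\pi\sigma\ \text{ on }\p\Omega,\qquad\int_{\p\Omega}N(\cdot,y)\sigma=0,
\]
extended by continuity to distinct $x,y\in\Ob$. For $\om\in\cP(\Ob)$ put
\[
h_\om=\int N(\cdot,y)\,d\om(y),\qquad \cF(\om)=\frac12\int_\Omega|\nabla h_\om|^2=-\pi\iint N\,d\om\,d\om\in[0,\infty].
\]
Mass on the boundary screens the boundary datum: in the weak sense,
\begin{equation}\label{screen}
\Delta h_\om=2\pi\om\ \text{ in }\Omega,\qquad\p_\nu h_\om=2\pi(\sigma-\om|_{\p\Omega})\ \text{ on }\p\Omega.
\end{equation}
We call a vector field $X$ \emph{tangential} if $X\cdot\nu=0$ on $\p\Omega$. Following Delort \cite{Delort} and Schochet \cite{Schochet}, we use the symmetrized kernel
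\[
H_X(x,y)=X(x)\cdot\nabla_xN(x,y)+X(y)\cdot\nabla_yN(x,y),\qquad x\ne y.
\]
It is bounded if $X$ is tangential and $C^1$, see Lemma~\ref{lem:H}. The test functions are
\[
\cT=\{\varphi\in C^2(\Ob):\p_\nu\varphi=0\text{ on }\p\Omega\}.
\]

\begin{definition}\label{def:weak}
A \emph{weak solution} of \eqref{mfe} is a weakly continuous curve $t\mapsto\om_t\in\cP(\Ob)$ such that $\om_t$ has no atoms for a.e.\ $t$ and
\begin{equation}\label{weak}
\int\varphi\,d\om_t-\int\varphi\,d\om_0=\int_0^t\iint H_{\nabla\varphi}\,d\om_s\,d\om_s\,ds\qquad\text{for all }\varphi\in\cT\text{ and all }t.
\end{equation}
\end{definition}

Restricting $\varphi$ to compact support in $\Omega$ gives the interior formulation of \cite{LZ,KS}. Our main result is the following.

\begin{theorem}\label{thm:limit}
Suppose that $n\to\infty$ and $n/L\to0$. Let $u_\e$ solve \eqref{gl}--\eqref{bc} with initial data in $H^1(\Omega)$ that satisfy \eqref{bc}, and assume that
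\begin{equation}\label{hyp}
\om_\e(0)\to\om_0\quad\text{weakly, for some }\om_0\in\cP(\Ob).
\end{equation}
Then every sequence $\e\to0$ has a subsequence for which there is a weak solution $\om$ on $[0,\infty)$, starting from $\om_0$, with the following properties. For every $T>0$,
\begin{align}
\sup_{t\le T}\Big|\int\varphi\,\om_\e(t)-\int\varphi\,d\om_t\Big|&\to0&&\text{for all }\varphi\in C(\Ob),\label{conv1}\\
\sup_{t\le T}\Big|\int\varphi\,\frac{J(u_\e(t))}{\pi n}-\int\varphi\,d\om_t\Big|&\to0&&\text{for all }\varphi\in C^1(\Ob),\label{conv2}\\
\frac{j(u_\e)}n&\to\nabla^\perp h_\om&&\text{in }L^2(0,T;L^p(\Omega)),\ 1\le p<2.\label{conv3}
\end{align}
\end{theorem}

Hypothesis \eqref{hyp} is just \eqref{conv1} at time zero. After extraction of a subsequence it follows from the leading order bound $E_\e(u_\e(0))\le(1+o(1))\pi nL$, by Lemma~\ref{lem:jac}. The measure $\om_0$ may have atoms, infinite energy, and mass on $\p\Omega$.

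The next theorem shows that a weak solution is transported by a square integrable velocity with no flux through the boundary.

\begin{theorem}\label{thm:energy}
Every weak solution satisfies $\cF(\om_t)\lesssim\log(2+1/t)$ for all $t>0$. There is a velocity field $V_t\in L^2(\om_t)$, tangent to $\p\Omega$ at $\om_t$-a.e.\ boundary point, such that for a.e.\ $t$
\begin{equation}\label{Vdef}
\int X\cdot V_t\,d\om_t=\iint H_X\,d\om_t\,d\om_t\qquad\text{for all tangential }X\in C^1(\Ob;\R^2).
\end{equation}
For $0<s<t$ and all $\varphi\in C^1(\Ob)$,
\begin{gather}
\int\varphi\,d\om_t-\int\varphi\,d\om_s=\int_s^t\int\nabla\varphi\cdot V_r\,d\om_r\,dr,\label{cont}\\
\cF(\om_t)+\pi\int_s^t\int|V_r|^2\,d\om_r\,dr=\cF(\om_s).\label{edi}
\end{gather}
If $\cF(\om_0)<\infty$, these identities also hold for $s=0$.
\end{theorem}

For bounded densities the limit is identified, still without any preparation of the data. We write $W_2$ for the quadratic Wasserstein distance.

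\begin{theorem}\label{thm:unique}
Let $\bom_0\in\cP(\Ob)$ have a density bounded by $M$ and compact support in $\Omega$. There are $T_*>0$ and a weak solution $\bom$ on $[0,T_*)$ with density bounded by $M$, whose support stays in a compact subset of $\Omega$ on each $[0,T]\subset[0,T_*)$. If $T_*<\infty$, then $\dist(\supp\bom_t,\p\Omega)\to0$ as $t\to T_*$. For each $T<T_*$ there is $C$ such that every weak solution $\om$ satisfies
\begin{equation}\label{stab}
W_2(\om_t,\bom_t)\le C\,W_2(\om_0,\bom_0)^{\exp(-Ct)},\qquad0\le t\le T.
\end{equation}
In particular, if $\om_0=\bom_0$ in Theorem~\ref{thm:limit}, then \eqref{conv1}--\eqref{conv3} hold for the whole family, with $\om=\bom$, for every $T<T_*$.
\end{theorem}

Our last theorem shows in what sense Theorem~\ref{thm:limit} is optimal.

\begin{theorem}\label{thm:sharp}
In \textup{(i)} and \textup{(ii)}, let $n\to\infty$ and $n/L\to0$.
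\begin{enumerate}
\item[(i)] For every $\om_0\in\cP(\Ob)$ there are initial data satisfying \eqref{hyp}.
\item[(ii)] Let $\Omega$ be the unit disc, $g_\e=e^{in\theta}$, and $\om_0$ the uniform measure on $\{|x|=\frac12\}$. There are two families of data satisfying \eqref{hyp} and $E_\e\le\pi nL+Cn^2$ with different limits. For the first, $\om_t$ is uniform on the circle $\{|x|^2=\min(\frac14+2t,1)\}$ for all $t$. For the second, $\om_t$ is uniform on the annulus $\{\frac14\le|x|^2\le\frac14+4t\}$ for $0<t\le\frac18$.
\item[(iii)] Suppose instead that $\liminf n/L>0$. If $u_\e$ satisfies \eqref{bc}, $|u_\e|\le1$ and $\limsup\int_\Omega\om_\e\le1$, then $J(u_\e)/\pi n$ converges in $C^1(\Ob)^*$ to the boundary measure $\sigma$.
\end{enumerate}
\end{theorem}

\subsection{Discussion}

Theorem~\ref{thm:limit} replaces the bound $n\le(\log\log L)^{1/4}$ of \cite{KS} by $n=o(L)$. It also removes the separation and preparation hypotheses and extends the equation to the boundary. Compared with the dilute case of \cite{Ser17}, it allows a boundary, needs no regularity of the limit, and tolerates an excess energy $o(nL)$ in place of $o(n^2)$. By Theorem~\ref{thm:sharp}(iii), once $n\gtrsim L$ the energy density and the Jacobian cannot converge to a common probability measure with mass in $\Omega$. This agrees with the change of equation found in \cite{Ser17}.

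The first example in Theorem~\ref{thm:sharp}(ii) shows that the Neumann condition in \eqref{mfe} can fail in finite time. It has to be replaced by \eqref{screen}, together with the no-flux condition contained in \eqref{cont}. Nonuniqueness for the limit equation with singular data is known, see the discussion in \cite{Ser17}. The point of (ii) is that both solutions are Ginzburg-Landau limits. Alternating between the two families gives a sequence that satisfies \eqref{hyp} and does not converge.

Stability around bounded densities has been studied by transport methods \cite{Loeper} and, for particle systems, by modulated energies \cite{Ros,JQWZ}. A multiscale metric is used in \cite{NS} for smooth densities. Those arguments need boundedness of both solutions, or control of the initial modulated energy or of the small scales. Estimate \eqref{stab} assumes nothing of this kind about $\om$.

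We do not prove uniqueness for bounded data after the time $T_*$. We also do not treat vorticities of both signs, or the compressible regime $n\gtrsim L$.

\subsection{Method}

We never follow individual vortices. Put
\[
f=\Delta u+\e^{-2}u(1-|u|^2),\qquad \T=\nabla u\otimes\nabla u-e_\e(u)I.
\]
Every $u\in H^2(\Omega)$ satisfies
\begin{equation}\label{ident}
\dive\T=(f,\nabla u),\qquad\dive j(u)=(iu,f),\qquad\operatorname{tr}\T=-\frac{(1-|u|^2)^2}{2\e^2},
\end{equation}
and solutions of \eqref{gl}--\eqref{bc} satisfy
\begin{equation}\label{local}
\frac d{dt}\int\varphi\,\om_\e=-\frac1{\pi n^2}\int\nabla\varphi\cdot(f,\nabla u)-\frac1{\pi n^2}\int\varphi|f|^2,\qquad\varphi\in C^1(\Ob).
\end{equation}
The task is to identify the limit of $\dive\T/n^2$, although $\T$ itself has size $nL\gg n^2$. For stationary solutions this was done by Sandier-Serfaty \cite{SS03}.

Section~\ref{sec:neumann} describes the Neumann function by reflection on a sphere. In Section~\ref{sec:local} we show that the potential energy is $O(n)$ at most times. For this we combine the Pohozaev identity with growing discs, an idea from \cite[Chapter 5]{SSbook} and \cite{Ser07}; see also \cite{BOS05}.

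Section~\ref{sec:stress} contains the central estimate. Up to errors controlled by the potential energy and by $f$, the tensor $\T$ is the stress tensor of the field generated by a vorticity of bounded mass. No separation of the vortices enters. In Section~\ref{sec:hydro} we pass to the limit. The only obstruction is a defect at atoms, as in \cite{Poupaud}, and a virial argument rules out atoms.

Theorem~\ref{thm:energy} is proved in Section~\ref{sec:energy} by a weighted form of Melnikov's three-point symmetrization \cite{Melnikov}. Theorem~\ref{thm:unique} is proved in Section~\ref{sec:unique}, where the semiconcavity of Kantorovich potentials controls the singular part of the repulsion. Section~\ref{sec:examples} contains the examples.

\section{The Neumann function}\label{sec:neumann}

Let $\Psi$ be a conformal diffeomorphism from $\Ob$ onto the closed upper half of the unit sphere $S^2\subset\R^3$. It is smooth up to the boundary, and $D\Psi^TD\Psi=mI$ with $m>0$. We write $p=\Psi(x)$ and $q=\Psi(y)$, and $^*$ denotes reflection in the equatorial plane. We also view $m$ as a Lipschitz function on $S^2$ with $m(p^*)=m(p)$. Distances on $S^2$ are Euclidean distances in $\R^3$.

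Since $\Delta_{S^2}\log|\cdot-q|=2\pi\delta_q-\frac12$, we have
\begin{equation}\label{N}
N(x,y)=\log|p-q|+\log|p-q^*|+P(x)+P(y),
\end{equation}
where $\Delta P=m$ in $\Omega$, $\p_\nu P=2\pi\sigma$, and the additive constant in $P$ is chosen suitably. Here $P\in C^1(\Ob)\cap C^\infty(\Omega)$. It follows that $|\nabla_xN|\lesssim|x-y|^{-1}$, and that $\nabla_x(N-\log|x-y|)$ is Lipschitz on $K\times\Ob$ for every compact $K\subset\Omega$. Replacing $\sigma$ by $\sigma_\e$ defines $N_\e$ and $P_\e$, and $\|P_\e-P\|_{C^1}\lesssim\|\sigma_\e-\sigma\|_{C^1}$.

\begin{lemma}\label{lem:H}
Let $X\in C^1(\Ob;\R^2)$ be tangential. Define $Y$ on $S^2$ by $Y(p)=D\Psi(x)X(x)$ and $Y(p^*)=Y(p)^*$, and put
\[
k_Y(p,q)=\frac{(Y(p)-Y(q))\cdot(p-q)}{|p-q|^2}.
\]
Then
\begin{equation}\label{H}
H_X(x,y)=k_Y(p,q)+k_Y(p,q^*)+X\cdot\nabla P(x)+X\cdot\nabla P(y).
\end{equation}
In particular $H_X$ is continuous off the diagonal and $|H_X|\lesssim\|X\|_{C^1}$.
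\end{lemma}

\begin{proof}
Formula \eqref{H} follows from \eqref{N} and the chain rule. Since $X$ is tangential, the two definitions of $Y$ agree on the equator. Hence $Y$ is Lipschitz on $S^2$, with constant $\lesssim\|X\|_{C^1}$.
\end{proof}

If $\Phi$ is smooth near $S^2$ and $\Phi(p^*)=\Phi(p)$, then $\varphi=\Phi\circ\Psi\in\cT$. By the Stone-Weierstrass theorem $\cT$ is therefore dense in $C(\Ob)$. For $X=\nabla\varphi$ we have
\begin{equation}\label{Y}
Y(p)=m(p)\big(\nabla\Phi(p)-(p\cdot\nabla\Phi(p))\,p\big)\qquad\text{on }S^2.
\end{equation}
For $\om\in\cP(\Ob)$, we let $\hom$ be the sum of $\Psi_\#\om$ and its reflection. This is a measure of mass $2$ on $S^2$.

For a bounded function $H$ defined off the diagonal of $\Ob\times\Ob$, let $H^\sharp$ be its upper semicontinuous envelope on $\Ob\times\Ob$.

\begin{lemma}\label{lem:pass}
Let $\mu_k$ be bounded in $L^1(\Omega)$ and converge weakly to $\om\in\cP(\Ob)$. Suppose that every weak limit point of $|\mu_k|$ is at most $C_0\om$. If $H$ is bounded and continuous off the diagonal, and $\Theta\in C(\Ob\times\Ob)$, then
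\[
\limsup_{k\to\infty}\Big|\iint H\mu_k\mu_k-\iint\Theta\,d\om\,d\om\Big|\le C_0^2\iint|H-\Theta|^\sharp\,d\om\,d\om.
\]
If $\om$ has no atoms, then $\iint H\mu_k\mu_k\to\iint H\,d\om\,d\om$.
\end{lemma}

\begin{proof}
We have $\iint\Theta\mu_k\mu_k\to\iint\Theta\,d\om\,d\om$, and every limit point of $|\mu_k|\otimes|\mu_k|$ is at most $C_0^2\,\om\otimes\om$. The inequality follows by upper semicontinuity. If $\om$ has no atoms, the diagonal is $\om\otimes\om$-null, and we let $\Theta\to H$ in $L^1(\om\otimes\om)$.
\end{proof}

\section{Localization results}\label{sec:local}

We first compare the Jacobian with the energy density. We use the following consequence of the Jacobian estimate of Jerrard-Soner \cite[Theorem 2.1]{JS02}. Let $U\subset\R^2$ be bounded and open and let $\lambda>1$. There are $\alpha,C>0$ such that, whenever $\int_Ue_\e(u)\le L^3$ and $\phi\in C_c^{0,1}(U)$,
\begin{equation}\label{JS}
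\Big|\int_U\phi J(u)\Big|\le\frac\lambda L\|\phi\|_\infty\int_{\supp\phi}e_\e(u)+C\e^\alpha\|\phi\|_{C^{0,1}}.
\end{equation}

\begin{lemma}\label{lem:jac}
Let $n/L\to0$, let $u_\e$ satisfy \eqref{bc}, and suppose that $\om_\e$ converges weakly to a finite measure $\om$ on $\Ob$. Then $\om(\Ob)\ge1$. If $\om(\Ob)=1$, then $\int\varphi J(u_\e)/\pi n\to\int\varphi\,d\om$ for all $\varphi\in C^1(\Ob)$.
\end{lemma}

\begin{proof}
Extend $u_\e$ to a slightly larger domain $U$, constantly along the normals to $\p\Omega$. In $U\setminus\Omega$ the Jacobian vanishes and the energy is $O(n^2)=o(nL)$. By \eqref{JS}, the functions $J(u_\e)/\pi n$ are bounded in the dual of $C_c^1(U)$, and each limit point $\mu$ satisfies $|\mu(\phi)|\le\|\phi\|_\infty\,\om(\supp\phi)$. Thus $\mu$ is a measure and $|\mu|\le\om$. Since $\int_\Omega J(u_\e)=\pi n$, we have $\mu(\Ob)=1$. Both claims follow.
\end{proof}

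In the rest of this section and in the next one, time plays no role and $1\le n\le L$. We call $u\in H^2(\Omega;\C)$ \emph{good} if it satisfies \eqref{bc} and
\begin{equation}\label{good}
|u|\le2,\qquad E_\e(u)\le4nL,\qquad F:=\|f\|_{L^2(\Omega)}\le L.
\end{equation}
For closed $K\subset\Ob$ we put
\[
w=1-|u|^2,\qquad\cW(K)=\e^{-2}\int_Kw^2,\qquad K_\e=\{x\in\Ob:\dist(x,K)\le2\e^{1/4}\}.
\]

\begin{proposition}\label{prop:pot}
Let $u$ be good. The set $Z=\{|w|\ge L^{-2}\}$ can be covered by finitely many discs whose radii sum to at most $\e^{1/2}$. For every closed $K\subset\Ob$,
\begin{equation}\label{pot}
\cW(K)\lesssim1+\frac1L\int_{K_\e}e_\e(u).
\end{equation}
In particular $\cW(\Ob)\lesssim n$.
\end{proposition}

We will use two elementary facts. First, $w$ vanishes on $\p\Omega$ and solves
\begin{equation}\label{weq}
-\tfrac12\Delta w+\e^{-2}|u|^2w=|\nabla u|^2+(u,f).
\end{equation}
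Second, let $\chi\in C^2(\Ob)$ with $0\le\chi\le1$. We have $\|g_\e\|_{C^2}\lesssim L^2$ and $\|\nabla u\|_2\lesssim L$. The Gagliardo-Nirenberg inequality and the $H^2$ estimate for the Dirichlet problem then give
\begin{equation}\label{L4}
\|\nabla(\chi u)\|_4^2\lesssim\|\chi u\|_\infty\|\chi u\|_{H^2}\lesssim\e^{-1}\cW(\supp\chi)^{1/2}+C_\chi L^2.
\end{equation}

We also need the growth lemma for discs \cite[Lemma 4.1, Theorem 4.2]{SSbook}. Given finitely many closed discs of total radius $r_0$, there are finite families $\mathcal B(s)$, $s\ge0$, of disjoint closed discs with total radius $e^sr_0$. Their union contains the given discs and increases with $s$. Apart from finitely many values of $s$, at which discs merge, each disc keeps its center and its radius grows by $\dot r=r$.

\begin{proof}[Proof of Proposition~\ref{prop:pot}]
1. We have $\cW(\Ob)\le16L^2$. By \eqref{L4} and Morrey's inequality, $\|u\|_{C^{1/2}}\lesssim(L/\e)^{1/2}$. Hence, if $x\in Z$, then $|w|\ge\frac12L^{-2}$ on $B_r(x)\cap\Omega$ with $r=c\e L^{-5}$. Such a disc contributes at least $cL^{-14}$ to $\cW$. A maximal disjoint family of them therefore has $O(L^{16})$ members. The doubled discs cover $Z$, and their total radius is $O(\e L^{11})\le\e^{1/2}$.

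2. Test \eqref{weq} with $\zeta=\max(-L^{-2},\min(w,L^{-2}))$. Since $\nabla w\cdot\nabla\zeta\ge0$ and $w\zeta\ge0$, we get
\[
\e^{-2}\int_{\Omega\setminus Z}w^2\lesssim\e^{-2}\int|u|^2w\zeta\le L^{-2}\int\big(|\nabla u|^2+2|f|\big)\lesssim1.
\]

3. Take a smooth field $X$ with $X=\nu$ on $\p\Omega$. By \eqref{ident} and \eqref{good},
\[
\frac12\int_{\p\Omega}\big(|\p_\nu u|^2-|\p_\tau u|^2\big)=\int_\Omega\T:\nabla X+X\cdot(f,\nabla u)\lesssim L^2.
\]
Since $|\p_\tau u|\lesssim n$, this gives $\int_{\p\Omega}|\T|\lesssim L^2$.

4. Let $B$ be a disc with center $a$ and radius $r_B$. Integrating $\dive(\T(x-a))$ over $B\cap\Omega$ and using \eqref{ident}, we find for a.e.\ radius
\begin{equation}\label{poh}
\cW(B\cap\Ob)\lesssim r_B\int_{\p B\cap\Omega}e_\e(u)+r_B\int_{B\cap\p\Omega}|\T|+r_B\int_{B\cap\Omega}|f||\nabla u|.
\end{equation}
Grow the discs of Step 1 for $0\le s\le L/4$. Their total radius stays below $\e^{1/4}$, so the part in $\Ob$ of any disc that meets $K$ lies in $K_\e$. Sum \eqref{poh} over the discs of $\mathcal B(s)$ that meet $K$. By Step 3, for a.e.\ $s$,
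\[
\cW(K\cap Z)\lesssim\sum_{B\in\mathcal B(s),\,B\cap K\ne\emptyset}r_B\int_{\p B\cap\Omega}e_\e(u)+\e^{1/4}L^2.
\]
The annuli swept out by the growing discs do not overlap. Hence the integral of the sum over $s\in[0,L/4]$ is at most $\int_{K_\e}e_\e(u)$. Averaging in $s$ and adding Step 2 proves \eqref{pot}.
\end{proof}

\section{Quantitative bounds on the stress tensor}\label{sec:stress}

Fix a smooth function $\beta$ on $[0,\infty)$ with $\beta(s)=1/s$ for $s\ge\frac12$. Writing $j=j(u)$, we define
\begin{equation}\label{mu}
\tilde\jmath=\beta(|u|^2)j,\qquad\mu=\frac1{2\pi n}\curl\tilde\jmath,\qquad h=\int N_\e(\cdot,y)\mu(y)\,dy.
\end{equation}
Where $|u|^2\ge\frac12$, the field $\tilde\jmath$ is the gradient of the phase. So $\mu$ is a vorticity supported in the vortex cores, and $\int_\Omega\mu=1$.

\begin{proposition}\label{prop:stress}
Let $u$ be good. Then $\|\mu\|_1\lesssim1$. For $\chi\in C^2(\Ob)$ with $0\le\chi\le1$, and for $\varphi\in C^1(\Ob)$,
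\begin{gather}
\int\chi^2|\mu|\lesssim\int_{(\supp\chi)_\e}\om_\e+\frac{C_\chi}n,\label{mu1}\\
\Big|\int\varphi\Big(\mu-\frac{J(u)}{\pi n}\Big)\Big|\lesssim\e^{1/2}\|\nabla\varphi\|_\infty,\label{mu2}\\
\Big\|\frac jn-\nabla^\perp h\Big\|_2\lesssim\frac1{\sqrt n}+\frac Fn.\label{mu3}
\end{gather}
For every tangential $X\in C^1(\Ob;\R^2)$,
\begin{equation}\label{force}
\Big|\frac1{\pi n^2}\int X\cdot(f,\nabla u)+\iint H_X\,\mu\mu\Big|\lesssim\|X\|_{C^1}\Big(\frac1n+\frac Fn+\frac{F^2}{n^2}+\|\sigma_\e-\sigma\|_{C^1}\Big).
\end{equation}
\end{proposition}

\begin{proof}
1. We begin with the cores. Let $K=\supp\chi$. By the Cauchy-Schwarz inequality and \eqref{L4},
\begin{equation}\label{core}
\int\chi^2|w||\nabla u|^2\lesssim\|w\|_{L^2(K)}\big(\|\nabla(\chi u)\|_4^2+C_\chi\big)\lesssim\cW(K)+C_\chi\e L^3.
\end{equation}
For $\chi=1$, Proposition~\ref{prop:pot} together with \eqref{L4} and \eqref{core} gives
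\begin{equation}\label{basic}
\|w\|_2\lesssim\e n^{1/2},\qquad\|\nabla u\|_4\lesssim\e^{-1/2}n^{1/4},\qquad\int|w||\nabla u|^2+\int|\nabla w|^2\lesssim n.
\end{equation}
The bound on $\nabla w$ comes from testing \eqref{weq} with $w$.

A direct computation gives $\curl\tilde\jmath=2(s\beta)'(|u|^2)J(u)$, which vanishes where $|u|^2\ge\frac12$. Hence
\[
|\curl\tilde\jmath|\lesssim|w||\nabla u|^2,\qquad|\tilde\jmath-j|\lesssim|w||\nabla u|.
\]
The first bound, with \eqref{core} and \eqref{pot}, proves \eqref{mu1} and $\|\mu\|_1\lesssim1$. The second, with \eqref{basic} and H\"older's inequality, gives
\begin{equation}\label{jj}
\|\tilde\jmath-j\|_{4/3}\lesssim\e^{1/2}n^{3/4},\qquad\|\tilde\jmath-j\|_2\lesssim n^{1/2},\qquad\|\tilde\jmath-j\|_4\lesssim\e^{-1/2}n^{1/4}.
\end{equation}
Since $\tilde\jmath=j$ on $\p\Omega$, an integration by parts proves \eqref{mu2}.

2. Next we decompose the current. We have $\mu\in L^2$, so $j_\star:=n\nabla^\perp h$ belongs to $H^1$. The field $\tilde\jmath-j_\star$ has zero curl and zero tangential trace. Thus it is the gradient of a function vanishing on $\p\Omega$. By \eqref{ident} this function is $\psi_1+\psi_2$, where $\psi_1,\psi_2\in H_0^1(\Omega)$ solve
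\[
\Delta\psi_1=(iu,f),\qquad\Delta\psi_2=\dive(\tilde\jmath-j).
\]
Setting $R=\nabla\psi_2+j-\tilde\jmath$, we obtain
\begin{equation}\label{hodge}
j=j_\star+\nabla\psi_1+R,\qquad\dive R=0,\qquad\|\psi_1\|_{H^2}\lesssim F.
\end{equation}
By the Calder\'on-Zygmund estimate, $R$ obeys the three bounds in \eqref{jj}. This proves \eqref{mu3}.

3. For a vector field $v$, put $\T_0(v)=v\otimes v-\frac12|v|^2I$. We claim that
\begin{equation}\label{TT}
\|\T-\T_0(j_\star)\|_1\lesssim n+nF+F^2.
\end{equation}
The pointwise identity
\[
\nabla u\otimes\nabla u=j\otimes j+\tfrac14\nabla w\otimes\nabla w+w\,\nabla u\otimes\nabla u,
\]
together with \eqref{basic} and $\cW(\Ob)\lesssim n$, gives $\|\T-\T_0(j)\|_1\lesssim n$. In the next bound the powers of $\e$ cancel:
\[
\|\T_0(j)-\T_0(j-R)\|_1\lesssim\|R\|_{4/3}\big(\|j\|_4+\|R\|_4\big)\lesssim n.
\]
Finally, $|\nabla_xN_\e|\lesssim|x-y|^{-1}$ and $\|\mu\|_1\lesssim1$ imply $\|j_\star\|_{3/2}\lesssim n$. Hence
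\[
\|\T_0(j_\star+\nabla\psi_1)-\T_0(j_\star)\|_1\lesssim\|j_\star\|_{3/2}\|\nabla\psi_1\|_3+\|\nabla\psi_1\|_2^2\lesssim nF+F^2.
\]
These three estimates prove \eqref{TT}.

4. It remains to handle the boundary. On $\p\Omega$ we have $\p_\tau u=2\pi n\sigma_\e\,iu$ and $j_\star\cdot\tau=2\pi n\sigma_\e$. Put $\xi=2\pi n\sigma_\e\,X\cdot\tau$. Since $X$ is tangential,
\[
X\cdot\T\nu=\xi\,j\cdot\nu,\qquad X\cdot\T_0(j_\star)\nu=\xi\,j_\star\cdot\nu\qquad\text{on }\p\Omega.
\]
Both expressions are linear in the normal component of the current. Extend $\xi$ to $\Omega$ with $\|\xi\|_{C^1}\lesssim n\|X\|_{C^1}$. By \eqref{hodge},
\[
\Big|\int_{\p\Omega}\xi\,(j-j_\star)\cdot\nu\Big|=\Big|\int_\Omega\nabla\xi\cdot(\nabla\psi_1+R)+\xi\Delta\psi_1\Big|\lesssim n\|X\|_{C^1}(F+1).
\]
Integrating by parts and using \eqref{TT}, we conclude that
\[
\Big|\int X\cdot\dive\T-\int X\cdot\dive\T_0(j_\star)\Big|\lesssim\|X\|_{C^1}(n+nF+F^2).
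\]
Now $\dive\T=(f,\nabla u)$, while $\dive\T_0(j_\star)=j_\star^\perp\curl j_\star=-2\pi n^2\mu\nabla h$. By symmetrization,
\[
2\int X\cdot\nabla h\,\mu=\iint H_X\,\mu\mu+2\int X\cdot\nabla(P_\e-P)\,\mu,
\]
and \eqref{force} follows.
\end{proof}

\section{Hydrodynamic limit}\label{sec:hydro}

By standard parabolic theory, \eqref{gl}--\eqref{bc} has a unique global solution. It is continuous in $H^1$, belongs to $H^2$ for $t>0$, and satisfies \eqref{local}.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
1. We first show that most times are good. By \eqref{local} with $\varphi=1$, the mass of $\om_\e(t)$ is nonincreasing. It tends to $1$ at $t=0$. Lemma~\ref{lem:jac}, applied at arbitrary times $t_\e$, shows that its infimum over $t$ also tends to $1$. Therefore
\begin{equation}\label{diss}
\kappa_\e:=\frac1{n^2}\int_0^\infty F(t)^2\,dt\to0.
\end{equation}
The function $z=|u|^2-1$ vanishes on $\p\Omega$ and satisfies
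\[
\frac nL\p_tz\le\Delta z-\frac2{\e^2}z(1+z).
\]
Comparison with the supersolution $n\e^2/(2Lt)$ shows that $|u|\le2$ for $t\ge\e^2$. So $u_\e(t)$ is good for $t$ outside the set
\[
I_\e=[0,\e^2]\cup\{t:F(t)>L\},\qquad|I_\e|\le\e^2+\kappa_\e n^2/L^2.
\]
In particular $|I_\e|L/n\to0$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{bad}
\frac1{n^2}\int_{I_\e}\int_\Omega|f||\nabla u|\lesssim\big(\kappa_\e|I_\e|L/n\big)^{1/2}\to0.
\end{equation}

Define $\mu_\e(t)$ by \eqref{mu} for $t\notin I_\e$, and put $\mu_\e(t)=0$ for $t\in I_\e$. Combining \eqref{local}, \eqref{force}, \eqref{diss} and \eqref{bad}, we obtain for a.e.\ $t$ and all $\varphi\in\cT$
\begin{equation}\label{approx}
\Big|\int\varphi\,\p_t\om_\e-\iint H_{\nabla\varphi}\,\mu_\e\mu_\e\Big|\le r_\e(t)\|\varphi\|_{C^2},
\end{equation}
where $\int_0^Tr_\e\to0$ for every $T$.

2. By \eqref{approx} and Lemma~\ref{lem:H}, for $s,t\le T$ and $\varphi\in\cT$,
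\[
\Big|\int\varphi\,(\om_\e(t)-\om_\e(s))\Big|\lesssim\|\varphi\|_{C^2}\big(|t-s|+o(1)\big).
\]
Since $\cT$ is dense in $C(\Ob)$, the Arzel\`a-Ascoli theorem gives a subsequence and a weakly continuous curve $\om_t\in\cP(\Ob)$ for which \eqref{conv1} holds. Lemma~\ref{lem:jac}, applied at times $t_\e\to t$, gives \eqref{conv2}.

Extract further so that $\sum_\e|I_\e|<\infty$. Then a.e.\ $t$ lies in only finitely many of the sets $I_\e$. For such $t$, \eqref{mu1} and \eqref{mu2} show that
\begin{equation}\label{dom}
\mu_\e(t)\to\om_t\text{ weakly, and every limit point of }|\mu_\e(t)|\text{ is at most }C\om_t.
\end{equation}

3. We claim that $\om_t$ has no atoms for a.e.\ $t$. Fix $\phi\in C_c^\infty(\R)$ with $\phi'(0)=\frac12$, and for $0<\delta<1$ put
\[
\Lambda_\delta(x,y)=\delta^2\phi\Big(\frac{|p-q|^2}{\delta^2}\Big)+\delta^2\phi\Big(\frac{|p-q^*|^2}{\delta^2}\Big),\qquad\varphi_{\delta,t}=\int\Lambda_\delta(\cdot,y)\,d\om_t(y).
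\]
The kernel $\Lambda_\delta$ is smooth and symmetric, $\Lambda_\delta(\cdot,y)\in\cT$, and $|\Lambda_\delta|\lesssim\delta^2$. Write $H_{\delta,t}=H_{\nabla\varphi_{\delta,t}}$. We differentiate $\iint\Lambda_\delta\,\om_\e\om_\e$ in time and apply \eqref{approx} to the test function $\int\Lambda_\delta(\cdot,y)\om_\e(t,y)\,dy$. This function converges in $C^2$ to $\varphi_{\delta,t}$, uniformly for $t\le T$. Hence
\begin{equation}\label{virial}
\limsup_{\e\to0}\Big|\int_0^T\iint H_{\delta,t}\,\mu_\e\mu_\e\,dt\Big|\lesssim\delta^2.
\end{equation}

Now fix $t$ satisfying \eqref{dom}. We have $\varphi_{\delta,t}=\Phi_\delta\circ\Psi$, where
\[
\Phi_\delta(p)=\delta^2\int\phi(|p-q|^2/\delta^2)\,d\hom_t(q).
\]
This function satisfies $|\nabla\Phi_\delta|\lesssim\delta$ and $|\nabla^2\Phi_\delta|\lesssim1$. By dominated convergence, $\nabla^2\Phi_\delta(p)\to\hom_t(\{p\})I$ at each $p\in S^2$ as $\delta\to0$. It follows that
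\[
|H_{\delta,t}|\lesssim\min\big(1,\delta/|x-y|\big).
\]
Near a point of the diagonal, \eqref{Y} gives
\[
k_Y(p,q)=m(p_0)\,\frac{(p-q)\cdot\nabla^2\Phi_\delta(p_0)(p-q)}{|p-q|^2}+O(\delta)+o(1)\qquad\text{as }p,q\to p_0.
\]
Over an interior point, the term $k_Y(p,q^*)$ in \eqref{H} tends to zero with $\delta$. Over a boundary point it has the same expansion as $k_Y(p,q)$, and $\hom_t$ has twice the mass of $\om_t$ there.

Accordingly, define $H_0(x,y)=0$ for $x\ne y$, and
\[
H_0(x,x)=m(x)\,\om_t(\{x\})\ \text{ for }x\in\Omega,\qquad H_0(x,x)=4m(x)\,\om_t(\{x\})\ \text{ for }x\in\p\Omega.
\]
We have shown that $\limsup_{\delta\to0}|H_{\delta,t}-\Theta|^\sharp\le|H_0-\Theta|$ everywhere, for every continuous $\Theta$. Apply Lemma~\ref{lem:pass}, let $\delta\to0$, and then let $\Theta\to H_0$ in $L^1(\om_t\otimes\om_t)$. The result is
\[
\lim_{\delta\to0}\limsup_{\e\to0}\Big|\iint H_{\delta,t}\,\mu_\e\mu_\e-A(t)\Big|=0,
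\]
where
\[
A(t)=\iint H_0\,d\om_t\,d\om_t\gtrsim\sum_{x\in\Ob}\om_t(\{x\})^3.
\]
All these quantities are uniformly bounded. So Fatou's lemma and \eqref{virial} give $\int_0^TA=0$, which proves the claim.

4. By Step 3, \eqref{dom} and Lemma~\ref{lem:pass},
\[
\iint H_{\nabla\varphi}\,\mu_\e\mu_\e\to\iint H_{\nabla\varphi}\,d\om_t\,d\om_t\qquad\text{for a.e.\ }t.
\]
Integrating \eqref{approx} in time and using dominated convergence, we obtain \eqref{weak}.

5. Finally we prove \eqref{conv3}. For $p<2$, the map $y\mapsto\nabla_xN(\cdot,y)$ is continuous from $\Ob$ to $L^p(\Omega)$. So by \eqref{dom}, the potentials $h$ in \eqref{mu} satisfy $\nabla h\to\nabla h_{\om_t}$ in $L^p$ for a.e.\ $t$, with a uniform bound. Together with \eqref{mu3} and \eqref{diss}, this gives the convergence on $[0,T]\setminus I_\e$.

For $t\in I_\e$ with $t\ge\e^2$ we have $\|j/n\|_2^2\lesssim L/n$. For $t\le\e^2$, the Sobolev inequality gives $\|j\|_p\le C_pL^2$. In both cases the contribution to \eqref{conv3} tends to zero.
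\end{proof}

\section{The energy of weak solutions}\label{sec:energy}

The time derivative of a regularized interaction energy is an integral over triples of points. The following lemma shows that its symmetrization is almost nonnegative. For constant $m$ and $b$, the expression $Q_b$ below is a multiple of the squared Menger curvature, which is Melnikov's identity \cite{Melnikov}.

Consider a triangle with distinct vertices $p_1,p_2,p_3\in S^2$. Let $\theta_i$ be the angle at $p_i$ and $l_i$ the length of the opposite side, labeled so that $l_1\le l_2\le l_3$. For a nondecreasing function $b:[0,2]\to[0,3]$, put $b_i=b(l_i)$, $a_i=m(p_i)l_i\cos\theta_i$, and
\[
Q_b=\frac{a_1(b_2+b_3)+a_2(b_1+b_3)+a_3(b_1+b_2)}{l_1l_2l_3},\qquad
\widetilde Q_b=\frac{a_1b_2b_3+a_2b_1b_3+a_3b_1b_2}{l_1l_2l_3}.
\]

\begin{lemma}\label{lem:tri}
There is a function $Q_b^+\ge0$ of the triangle, additive in $b$, such that
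\[
Q_b\ge Q_b^+-\frac{Cb(l_3)}{l_3},\qquad\widetilde Q_b\le3Q_b^+,\qquad Q_b^+\gtrsim\frac{b(l_3)-b(\frac9{10}l_3)}{l_3^2}.
\]
\end{lemma}

\begin{proof}
Put $a=a_1+a_2+a_3$. Then
\begin{align*}
l_1l_2l_3\,Q_b&=(b_1+b_2)a+a_1(b_3-b_1)+a_2(b_3-b_2),\\
l_1l_2l_3\,\widetilde Q_b&=b_1b_2a+a_1b_2(b_3-b_1)+a_2b_1(b_3-b_2).
\end{align*}
The angles $\theta_1$ and $\theta_2$ are acute, so $a_1,a_2\ge0$. By the law of sines,
\[
\sum_il_i\cos\theta_i=2l_1\sin\theta_2\sin\theta_3\ge0.
\]
Comparing $m(p_1)$ and $m(p_2)$ with $m(p_3)$, we deduce that $a^+:=a+2\operatorname{Lip}(m)\,l_1l_2\ge0$. Define $Q_b^+$ by replacing $a$ with $a^+$ in the formula for $Q_b$. The first two inequalities are then immediate.

For the third, suppose first that $l_1\le\frac9{10}l_3$. Since $\cos\theta_1\ge\frac12$, the term $a_1(b_3-b_1)$ gives the bound. If $l_1>\frac9{10}l_3$, then $\cos\theta_i\ge\frac3{10}$ for all $i$. Thus $a^+\ge a_2\gtrsim l_3$, and $l_1l_2l_3\,Q_b^+\ge a_2b_3$.
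\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
1. Fix $0<\delta<1$, and write $r_\delta=(r^2+\delta^2)^{1/2}$. Put
\[
\Lambda(r)=-\log r_\delta-2r_\delta^{1/2},\qquad b=-r\Lambda'=b^0+b^1,\qquad b^0=\frac{r^2}{r_\delta^2},\qquad b^1=\frac{r^2}{r_\delta^{3/2}}.
\]
Both $b^0$ and $b^1$ are nondecreasing, and $b\le3$ on $[0,2]$. Moreover $r(b^1)'\ge\frac12b^1$ and $b(r)/r\le3/r_\delta$. Lemma~\ref{lem:tri} therefore gives
\begin{equation}\label{Qb}
Q_b^+\ge Q_{b^1}^+\gtrsim(l_3^2+\delta^2)^{-3/4},\qquad Q_b\ge\tfrac12Q_b^+-C.
\end{equation}
Define
\begin{gather*}
\cG(t)=\iint\Lambda(|p-q|)\,d\hom_t\,d\hom_t,\qquad\cD(t)=\iiint Q_b^+\,d\hom_t\,d\hom_t\,d\hom_t,\\
U_b(p)=\int b(|p-z|)\frac{p-z}{|p-z|^2}\,d\hom_t(z).
\end{gather*}
We work at times when $\om_t$ has no atoms, so that almost every triple consists of distinct points. Expanding the square and symmetrizing, we find
\begin{equation}\label{U}
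\int m|U_b|^2\,d\hom_t=\frac13\iiint\widetilde Q_b\le\cD.
\end{equation}
The same bound holds for $U_{b^0}$, because $Q_{b^0}^+\le Q_b^+$.

2. We claim that, for a.e.\ $t$,
\begin{equation}\label{Gprime}
\cG'\le C-c\cD.
\end{equation}
Let $\Phi_t(p)=\int\Lambda(|p-z|)\,d\hom_t(z)$ and $\varphi_t=\Phi_t\circ\Psi\in\cT$. We have
\[
\cG(t)-\cG(s)=2\int(\varphi_t+\varphi_s)\,d(\om_t-\om_s),
\]
and $t\mapsto\varphi_t$ is continuous in $C^2$. So $\cG$ is Lipschitz, and \eqref{weak} and \eqref{H} give
\[
\cG'=2\iint k_Y\,d\hom_t\,d\hom_t+8\int\nabla\varphi_t\cdot\nabla P\,d\om_t.
\]
Here $Y$ is given by \eqref{Y}, with $\nabla\Phi_t=-U_b$. By \eqref{U}, the last term is $O(\cD^{1/2})$.

On the sphere $p\cdot(p-z)=\frac12|p-z|^2$. Hence the normal term in \eqref{Y} contributes $O(1)$ to $k_Y$, and
\[
k_Y(p,q)=-\int\big[B(p,q,z)+B(q,p,z)\big]\,d\hom_t(z)+O(1),
\]
where
\[
B(p,q,z)=m(p)\,b(|p-z|)\frac{(p-z)\cdot(p-q)}{|p-z|^2|p-q|^2}.
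\]
For fixed $\delta$ the bracket is bounded, since it is a difference quotient of a Lipschitz function. The sum of the bracket over the three choices of the vertex $z$ is $Q_b$. Therefore
\[
\cG'=-\frac23\iiint Q_b+O(1+\cD^{1/2}),
\]
and \eqref{Gprime} follows from \eqref{Qb}.

3. For $s\ge\delta$, the first bound in \eqref{Qb} gives $\int\hom_t(B_s(p))^2\,d\hom_t(p)\lesssim\cD s^{3/2}$. By the Cauchy-Schwarz inequality, $(\hom_t\otimes\hom_t)(|p-q|<s)\lesssim\cD^{1/2}s^{3/4}$. Hence
\[
-C\le\cG\le C\int_\delta^2\min\big(1,\cD^{1/2}s^{3/4}\big)\frac{ds}s\lesssim\log(2+\cD).
\]
With \eqref{Gprime} this gives $\cG'\le C-ce^{c\cG}$, and so $\cG(t)\lesssim\log(2+1/t)$. The constants do not depend on $\delta$. Letting $\delta\to0$ and using \eqref{N}, we obtain the bound on $\cF(\om_t)$.

By \eqref{Gprime}, the integral $\int_s^t\cD$ is also bounded uniformly in $\delta$. This holds for $s>0$, and for $s=0$ if $\cF(\om_0)<\infty$.

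4. Let $N^\delta$ be obtained from \eqref{N} by replacing $\log r$ with $\log r_\delta$. Let $\Pi_x$ be the identity for $x\in\Omega$, and the projection onto the tangent line for $x\in\p\Omega$. Put
\[
V_t^\delta(x)=2\Pi_x\int\nabla_xN^\delta(x,y)\,d\om_t(y).
\]
Then $|V^\delta|\lesssim1+|U_{b^0}|$. By \eqref{U} and Step 3, a subsequence of $V^\delta$ converges weakly in $L^2(d\om_r\,dr)$ on each of the above time intervals. The limit $V$ satisfies $V=\Pi V$.

For tangential $X$, the integral $\int X\cdot V_t^\delta\,d\om_t$ is the double integral of the right side of \eqref{H}, with its first two terms multiplied by $b^0(|p-q|)$ and $b^0(|p-q^*|)$. Dominated convergence gives \eqref{Vdef}. Hence \eqref{cont} holds for $\varphi\in\cT$.

Now let $\varphi\in C^\infty(\Ob)$. Take a smooth extension $\psi$ of $\p_\nu\varphi$, and $\zeta\in C_c^\infty(\R)$ with $\zeta(0)=0$ and $\zeta'(0)=1$. For large $k$, the function
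\[
\varphi_k=\varphi+k^{-1}\zeta\big(k\dist(\cdot,\p\Omega)\big)\psi
\]
belongs to $\cT$. Moreover $\varphi_k\to\varphi$ uniformly, and $\nabla\varphi_k\to\Pi\nabla\varphi$ pointwise and boundedly on $\Ob$. Since $V=\Pi V$, this proves \eqref{cont} for smooth $\varphi$, and then for $\varphi\in C^1(\Ob)$ by density.

Finally, arguing as at the start of Step 2, we get from \eqref{cont}
\[
\iint N^\delta\,d\om_t\,d\om_t-\iint N^\delta\,d\om_s\,d\om_s=\int_s^t\int V^\delta\cdot V\,d\om_r\,dr.
\]
We let $\delta\to0$, using monotone convergence on the left and weak convergence on the right. This gives \eqref{edi}.
\end{proof}

\section{Proof of Theorem~\ref{thm:unique}}\label{sec:unique}

We first prove stability and then construct the bounded solution.

\begin{proposition}\label{prop:stab}
Let $\bom$ be a weak solution on $[0,T]$ with density at most $M$ and support in a fixed compact set $K\subset\Omega$. Then \eqref{stab} holds for every weak solution $\om$, with $C=C(\Omega,\sigma,K,M)$.
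\end{proposition}

\begin{proof}
Constants in this proof may depend on $K$ and $M$. We use a truncated cost, so that the Kantorovich potential of $\om$ is constant near $\p\Omega$. Put
\[
\eta=\tfrac14\dist(K,\p\Omega),\qquad c(x,y)=\tfrac12\min(|x-y|,\eta)^2.
\]
Let $\rho_\delta$ be an even mollifier supported in $B_\delta$, with $\delta<\min(\eta,1)$, and put $\om_t^\delta=\rho_\delta*\om_t$. Let $D(t)$ be the optimal transport cost between $\om_t$ and $\bom_t$ for the cost $c$. Let $D_\delta(t)$ be the one between $\om_t^\delta$ and $\bom_t$. Then $D$ is comparable to $W_2^2$, and $D_\delta\to D$ uniformly as $\delta\to0$.

1. Fix $t$, and let $\gamma$ be an optimal plan for $D_\delta(t)$. By Kantorovich duality \cite{Villani}, there are functions $\varphi,\psi$ on $\R^2$ such that $\varphi(x)+\psi(y)\le c(x,y)$ everywhere, with equality $\gamma$-a.e. Starting from a continuous optimal potential $\psi_0$ on $K$, we may take
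\[
\varphi(x)=\min_{y\in K}\big(c(x,y)-\psi_0(y)\big),\qquad\psi(y)=\inf_{x\in\R^2}\big(c(x,y)-\varphi(x)\big).
\]
Then $\varphi$ is constant where $\dist(x,K)\ge\eta$. Both functions are $\eta$-Lipschitz, and both become concave after subtracting $\frac12|\cdot|^2$, because $c$ has these properties in each variable. Thus
\begin{equation}\label{semi}
k_X(x,x'):=\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}\le1\qquad\text{for }X=\nabla\varphi,\ \nabla\psi,\ \rho_\delta*\nabla\varphi.
\end{equation}

Both marginals of $\gamma$ have densities. So for $\gamma$-a.e.\ $(x,y)$, the function $\varphi$ is differentiable at $x$ and $\psi$ is differentiable at $y$. At such a pair $|x-y|\ne\eta$, since a differentiable function cannot touch a concave corner from below. Hence
\begin{equation}\label{xi}
\nabla\varphi(x)=-\nabla\psi(y)=\xi,\qquad\text{where }\xi=(x-y)\mathbf 1_{\{|x-y|<\eta\}}.
\end{equation}

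2. For every $s$, duality gives
\[
D_\delta(t)-D_\delta(s)\le\int\rho_\delta*\varphi\,d(\om_t-\om_s)+\int\psi\,d(\bom_t-\bom_s).
\]
The function $\rho_\delta*\varphi$ belongs to $\cT$. Since $\bom$ is bounded and supported in $K$, equation \eqref{weak} for $\bom$ extends by approximation to Lipschitz test functions. It follows that $D_\delta$ is Lipschitz.

The integrand in \eqref{weak} for $\om$ is continuous at each time when $\om_t$ has no atoms. The one for $\bom$ equals $2\int\nabla\psi\cdot\nabla h_{\bom_s}\,d\bom_s$. It is continuous in $s$, because $\bom_s$ is weak-$*$ continuous in $L^\infty$ and $\nabla h_{\bom_s}$ is continuous in $C(K)$. Letting $s\uparrow t$, we obtain for a.e.\ $t$
\begin{equation}\label{Dprime}
D_\delta'(t)\le\iint H_{\rho_\delta*\nabla\varphi}\,d\om_t\,d\om_t+\iint H_{\nabla\psi}\,d\bom_t\,d\bom_t.
\end{equation}

3. Let $\Gamma(x,x')$ be a bounded Lipschitz function on $\R^4$ that equals $\nabla_x(N(x,x')-\log|x-x'|)$ when $\dist(x,K)\le2\eta$ and $x'\in\Ob$. In both integrals of \eqref{Dprime},
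\[
H_X=k_X+X(x)\cdot\Gamma(x,x')+X(x')\cdot\Gamma(x',x).
\]
Put $\ell=\delta^{1/4}$. Let $\vartheta$ be the radial function that vanishes on $B_\ell$, equals $1$ outside $B_{2\ell}$, and is affine in the radius in between. By \eqref{semi}, in the first integral
\[
k_X\le\vartheta(x-x')k_X+\mathbf 1_{\{|x-x'|\le2\ell\}}.
\]
The kernel $\vartheta(x-x')\frac{x-x'}{|x-x'|^2}+\Gamma(x,x')$ has Lipschitz constant $O(\ell^{-2})$. So we may move the mollifier from $\nabla\varphi$ to the two measures, with an error $O(\delta\ell^{-2})$. Using \eqref{xi}, we arrive at
\begin{equation}\label{Dprime2}
D_\delta'\le\iint\mathcal I\,d\gamma\,d\gamma+2\iint\xi\cdot\big(\Gamma(x,x')-\Gamma(y,y')\big)\,d\gamma\,d\gamma+Ce_\delta(t).
\end{equation}
Here the two copies of $\gamma$ carry the variables $(x,y)$ and $(x',y')$, and
\begin{align*}
\mathcal I&=\vartheta(x-x')\,k_{\nabla\varphi}(x,x')+k_{\nabla\psi}(y,y'),\\
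e_\delta(t)&=\delta^{1/2}+(\om_t\otimes\om_t)(|x-x'|\le4\ell).
\end{align*}
Since $\om_t$ has no atoms for a.e.\ $t$, we have $\int_0^Te_\delta\to0$. The second term in \eqref{Dprime2} is at most $C\int|x-y|^2\,d\gamma\le CD_\delta$.

4. By \eqref{semi} we have $\mathcal I\le2$. This one-sided bound is where the repulsive sign is used. The pairs with $\vartheta(x-x')<1$ therefore contribute at most $2e_\delta$. Those with $|x-y|\ge\eta$ or $|x'-y'|\ge\eta$ contribute at most $CD_\delta$.

For the remaining pairs, $x-x'=y-y'+\xi-\xi'$, and
\[
\mathcal I=(\xi-\xi')\cdot\Big(\frac{x-x'}{|x-x'|^2}-\frac{y-y'}{|y-y'|^2}\Big)\le\frac{|\xi-\xi'|^2}{|x-x'||y-y'|}.
\]
We use this bound when $|\xi-\xi'|\le\frac12|y-y'|$, and $\mathcal I\le2$ otherwise. In both cases
\[
\mathcal I\le C\min\Big(1,\frac{|\xi|^2}{|y-y'|^2}\Big)+C\min\Big(1,\frac{|\xi'|^2}{|y-y'|^2}\Big).
\]
Since $\bom_t\le M$, the integral of the first term in $y'$ is at most $C|\xi|^2\log(C/|\xi|^2)$. The second term is symmetric to it. Jensen's inequality and $\int|\xi|^2\,d\gamma\le2D_\delta$ now give
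\[
D_\delta'\le CD_\delta\log(C/D_\delta)+Ce_\delta.
\]
Integrating in time and letting $\delta\to0$, we find
\[
D(t)\le D(0)+C\int_0^tD\log(C/D).
\]
Osgood's lemma gives \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Every probability density $\om\le M$ satisfies $|2\nabla h_\om|\le A$ with $A=A(\Omega,\sigma,M)$. Let $d=\dist(\supp\bom_0,\p\Omega)$, and let $\chi\in C_c^\infty(\Omega)$ equal $1$ at distance at least $d/4$ from $\p\Omega$. For small $\delta$, the regularized equation
\[
\p_t\om+\dive\big(2\chi\,(\rho_\delta*\nabla h_\om)\,\om\big)=0
\]
has a Lipschitz interaction kernel, so it can be solved by characteristics. Where $\chi=1$, the velocity has divergence $4\pi\rho_\delta*\om\ge0$. As long as the support stays in that region, we therefore have $\om\le M$, and the speed is at most $A$. This covers the interval $0\le t\le d/2A$.

As $\delta\to0$, a subsequence converges weak-$*$ in $L^\infty$, uniformly in $t$, and the velocities converge uniformly on the supports. The limit is a weak solution. We continue it by restarting the construction, and Proposition~\ref{prop:stab} shows that the continuations agree. If the maximal time $T_*$ is finite, then $\dist(\supp\bom_t,\p\Omega)\le2A(T_*-t)$. The remaining assertions follow from Proposition~\ref{prop:stab} and Theorem~\ref{thm:limit}.
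\end{proof}

\section{Optimality}\label{sec:examples}

We use the standard construction of initial data from the canonical harmonic map \cite{BBH}.

\begin{lemma}\label{lem:data}
Let $n\to\infty$ and $n/L\to0$. Let $a_1,\dots,a_n$ have mutual distances at least $2n^{-2}$ and distance at least $d>0$ from $\p\Omega$. Suppose that
\[
\frac1n\sum_i\delta_{a_i}\to\om_0,\qquad-\frac1{n^2}\sum_{i\ne k}\log|a_i-a_k|\le A.
\]
Then there are data satisfying \eqref{bc}, \eqref{hyp} and $E_\e\le\pi nL+(\pi A+C_d)n^2$.
\end{lemma}

\begin{proof}
Let $h=\sum_iN_\e(\cdot,a_i)$, and let $u_\star$ be the $S^1$-valued map with $j(u_\star)=\nabla^\perp h$ and boundary values $g_\e$. Put
\[
u=u_\star\prod_i\min(1,|x-a_i|/\e).
\]
Each disc $B_\e(a_i)$ carries energy $O(1)$. Let $\lambda_i$ be the uniform probability measure on $\p B_\e(a_i)$. Outside these discs, $h$ equals the potential of $\sum_i\lambda_i$, by the mean value property. The energy there is thus at most
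\[
-\pi\sum_{i,k}\iint N_\e\,d\lambda_i\,d\lambda_k\le\pi nL-\pi\sum_{i\ne k}\log|a_i-a_k|+C_dn^2.
\]
Each annulus $\{\e<|x-a_i|<n^{-2}\}$ carries energy at least $\pi(L-2\log n)$. These annuli account for all but $o(nL)$ of the energy, and \eqref{hyp} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
1. Suppose first that $\om_0$ has bounded density and compact support in $\Omega$. Divide the plane into squares $Q$ of side $n^{-1/4}$. In each one, place $n\om_0(Q)+O(1)$ points on a regular subgrid, with $n$ points in total. The mutual distances are at least $cn^{-1/2}$, with $c$ depending on $\om_0$. This makes the logarithm uniformly integrable, so
\[
-\frac1{n^2}\sum_{i\ne k}\log|a_i-a_k|\to-\iint\log|x-y|\,d\om_0\,d\om_0.
\]
Hence Lemma~\ref{lem:data} applies. Such measures are dense in $\cP(\Ob)$, and a diagonal argument proves (i).

2. In the setting of (ii), $N(x,y)=\log|x-y|+\log|1-x\bar y|$. The second term integrates to zero against any rotation invariant measure.

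For the first family, take $a_k=\frac12e^{2\pi ik/n}$. Since $\prod_{k\ne i}|a_i-a_k|=n2^{1-n}$, Lemma~\ref{lem:data} applies with $A=\log2$. The data satisfy $u(e^{2\pi i/n}x)=u(x)$, and the flow preserves this symmetry. So every limit $\om_t$ is rotation invariant.

Fix $t$ satisfying \eqref{dom}. By Proposition~\ref{prop:pot}, we have $|u|^2\ge\frac12$ on $\p B_r$ for all $r\in(0,1)$ outside a set of measure at most $2\e^{1/2}$. For these radii the symmetry gives
\[
\int_{B_r}\mu_\e=\frac1n\deg(u,\p B_r)\in\mathbb Z.
\]
If $\om_t(\p B_r)=0$, we choose such radii $r_\e\to r$ and conclude from \eqref{dom} that $\om_t(B_r)\in\{0,1\}$. Thus $\om_t$ is uniform on a circle of some radius $R(t)$. This holds for a.e.\ $t$, and by continuity for all $t$.

While $R<1$, we test \eqref{weak} with a function equal to $|x|^2$ near the circle. This gives $(R^2)'=2$. At $t=\frac38$ we have $\om_t=\sigma$, so $\cF(\om_t)=0$. By \eqref{edi} and \eqref{cont}, the solution is constant afterwards. The limit is the same for every subsequence, so the whole family converges.

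3. For $0<\ell\le\frac18$ and $0\le t\le\frac18$, let $\om_t^\ell$ be the uniform probability measure on
\[
\{\tfrac14\le|x|^2\le\tfrac14+\ell+4t\}.
\]
Its velocity field is $2\om_t^\ell(B_{|x|})\,x/|x|^2$, and one checks directly that $\om^\ell$ is a bounded weak solution. Also $-\iint\log|x-y|\,d\om_0^\ell\,d\om_0^\ell\le\log2$. Step 1 provides data for $\om_0^\ell$ with $E_\e\le\pi nL+Cn^2$ for small $\e$, where $C$ is independent of $\ell$. By Theorem~\ref{thm:limit} and Proposition~\ref{prop:stab}, the corresponding densities converge to $\om_t^\ell$, uniformly for $t\le\frac18$. Letting $\ell=\ell(\e)\to0$ slowly enough gives the second family.

4. For (iii), we start from
\[
\int_\Omega\varphi\,\frac{J(u_\e)}{\pi n}=\int_{\p\Omega}\varphi\,\sigma_\e-\frac1{2\pi n}\int_\Omega\nabla^\perp\varphi\cdot j(u_\e).
\]
It suffices to show that $j(u_\e)/n\rightharpoonup0$ in $L^2(\Omega)$. Since $C(\Ob)$-bounded gradients are not precompact in $L^2$, this gives the convergence against each fixed $\varphi\in C^1(\Ob)$, which is the sense intended in (iii). Pass to a subsequence with $n/L\to\kappa\in(0,\infty]$. If $\kappa=\infty$, then $\|j/n\|_2^2\le2E_\e/n^2\to0$.

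If $\kappa<\infty$, extend $u_\e$ to $U$ as in Lemma~\ref{lem:jac}, and let $v$ be a weak limit of $j/n$ in $L^2(U)$. The lower bound of Jerrard-Soner \cite{JS02b} for energies of order $L^2$ states, in our normalization, that
\[
\liminf\frac1{n^2}\int_Ue_\e(u_\e)\ge\frac12\int_U|v|^2+\frac1{2\kappa}|\curl v|(U).
\]
By \eqref{sigma}, the energy in $U\setminus\Omega$, divided by $n^2$, converges to $\frac12\int_{U\setminus\Omega}|v|^2$. Moreover $|\curl v|(U)\ge2\pi$. Hence
\[
\frac\pi\kappa\ge\liminf\frac{E_\e(u_\e)}{n^2}\ge\frac12\int_\Omega|v|^2+\frac\pi\kappa,
\]
and $v=0$ in $\Omega$.
\end{proof}

\end{document}
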